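\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\En}{\mathscr{E}}
\newcommand{\DD}{\mathcal{D}}
\renewcommand{\d}{\partial}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title[Energy profiles and the critical exponent]{Energy profiles and the critical H\"older exponent\\ for the continuity equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

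\begin{abstract}
We characterize the energy profiles of compactly supported $C^\beta$ solutions of the continuity equation with a divergence-free $C^\alpha$ vector field, for all $0<\alpha<1$ and $0\le\beta\le1$. In particular, we show that the energy is conserved at the critical exponent $\alpha+2\beta=1$.
\end{abstract}

\maketitle

\section{Introduction}

We study bounded solutions $u\colon\RR\times\RR^d\to\RR$ of the \emph{continuity equation} driven by an incompressible vector field $\bb\colon\RR\times\RR^d\to\RR^d$:
\begin{gather}
\d_t u+\div(u\bb)=0,\label{continuity}\\
\div\bb=0.\label{div-free}
\end{gather}
We always use the representative of $u$ which is weakly continuous in time, so that the \emph{energy}
\[
\En(t):=\int_{\RR^d}u^2(t,x)\,dx
\]
is defined for every $t$. For compactly supported $u$ the energy is constant as soon as $u$ is \emph{renormalized}, that is, as soon as $H(u)$ solves \eqref{continuity} for all $H\in C^2(\RR)$. This is the case for Sobolev fields \cite{DPL} and for $BV$ fields \cite{Amb}.

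For rougher fields the energy can vary, as in the example of Depauw \cite{Dep}. Crippa, Gusev, Spirito and Wiedemann \cite{CGSW} proved by convex integration that any bounded $E\ge0$ which is continuous on a bounded open interval and vanishes elsewhere coincides \emph{almost everywhere} with the energy of infinitely many bounded pairs $(\bb,u)$. They asked whether this can be achieved at every time.

Later work has concentrated on fields $\bb\in C^\alpha_x$ and scalars $u\in C^\beta_x$, where the Obukhov--Corrsin theory predicts a threshold at $\alpha+2\beta=1$. If $\alpha+2\beta>1$, the commutator estimate of \cite{CET} gives conservation of energy; see \cite{AW,DEIJ,CCS}. Below the threshold, non-conservative solutions have been obtained as limits of vanishing diffusivity. Those of Colombo, Crippa and Sorella \cite{CCS} and of Elgindi and Liss \cite{EL} exist for all $\alpha+2\beta<1$, but the $C^\beta$ norm of the scalar is only controlled in $L^q_t$ with $q\le4$. Burczak, Sz\'ekelyhidi and Wu \cite{BSW}, building on Armstrong and Vicol \cite{AV}, obtained bounds which are uniform in time when $\alpha<1/3$. See also \cite{HCR,LLT} for related examples. These works do not prescribe the energy profile. To our knowledge, both the critical case $\alpha+2\beta=1$ and the sharpness of the threshold with uniform bounds for $\alpha\ge1/3$ were open.

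In this paper we determine all possible profiles. Let $d\ge2$, $0<\alpha<1$ and $0\le\beta\le1$. We prove (Theorem~\ref{t:main}) that a compactly supported function $E\ge0$ is, at \emph{every} time, the energy of a compactly supported pair $\bb\in L^\infty_tC^\alpha_x$, $u\in L^\infty_tC^\beta_x$ if and only if
\begin{itemize}
\item $E$ is bounded and lower semicontinuous, when $\beta=0$ (that is, $u$ is merely bounded);
\item $E\in C^{2\beta/(1-\alpha)}$, when $\beta>0$ and $\alpha+2\beta<1$;
\item $E\equiv0$, when $\alpha+2\beta\ge1$.
\end{itemize}
The first statement contains the theorem of \cite{CGSW} and answers the question raised there. In the second there is no loss in the exponent, and one field $\bb$ serves for all $\beta$ and all profiles supported in a given interval. For the Euler equations the analogous bound on the regularity of the energy is due to Isett \cite{Is1}, and its sharpness was studied in \cite{IO,DRT}. We do not claim that our solutions are limits of vanishing diffusivity.

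The third statement includes the case of equality, in which the commutator estimate only shows that the energy flux is bounded. We prove that critical solutions are nevertheless renormalized (Theorem~\ref{t:critical}). As a consequence, a scalar which dissipates anomalously cannot stay bounded in the H\"older space with the exact Obukhov--Corrsin exponent (Corollary~\ref{c:AD}).

We first show, in an abstract setting, how to prescribe the energy when the field admits short-lived solutions at every time scale (see \S\ref{framework}). We then treat the critical exponent (see \S\ref{critical}). Finally we construct a suitable field and prove the characterization (see \S\ref{application}). The field consists of alternating shears inserted at all scales in Lagrangian coordinates, an idea taken from \cite{AV}. Our shears are undone after use, in the spirit of the mixing and unmixing in \cite{Dep}, and our way of redistributing the error in time is related to the temporal correctors of \cite{CL}.

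\section{Prescribing the energy by means of pulses}\label{framework}

For $0\le\theta\le1$ we write $[f]_\theta:=\sup_{x\ne y}|f(x)-f(y)|/|x-y|^\theta$ and $\|f\|_{C^\theta}:=\sup|f|+[f]_\theta$. Thus $C^0$ is to be read as $L^\infty$. By $C^\alpha_{t,x}$ we denote the bounded functions which are $\alpha$-H\"older jointly in time and space, and $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\RR^d)$.

In this section we fix $0<\alpha<1$ and $0<\beta'<(1-\alpha)/2$. Given $0<\beta<\beta'$ and an integer $T\ge2$, we put
\[
\gamma:=\frac{2\beta}{1-\alpha},\qquad \gamma':=\frac{2\beta'}{1-\alpha},\qquad \tau_k:=T^{-k},\qquad \ell_k:=\tau_k^{1/(1-\alpha)}.
\]
Then $\gamma<\gamma'<1$, $\ell_k^{2\beta}=\tau_k^\gamma$ and $\ell_k^{2\beta'}=\tau_k^{\gamma'}$.

\begin{definition}[Pulses]\label{d:pulses}
Let $\bb$ be a field on $\RR\times\RR^2$. A \emph{family of pulses} for $\bb$ consists of continuous solutions $v_{k,j}$ of \eqref{continuity}, indexed by $k\ge0$ and $j\in\ZZ$, such that for some $T$, some $C_0$ and some functions $\psi_k$:
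\begin{itemize}
\item $v_{k,j}$ is supported in $[j\tau_k,(j+1)\tau_k]\times B_{C_0}$;
\item $|v_{k,j}|\le C_0$ and $[v_{k,j}(t)]_{\beta'}\le C_0\ell_k^{-\beta'}$ for all $t$;
\item $\int v_{k,j}^2(t,x)\,dx=\psi_k(t/\tau_k-j)$ for all $t$, and $\int\psi_k=1$.
\end{itemize}
\end{definition}

\begin{assumption}\label{a:pulses}
There is a divergence-free field $\bb\in C^\alpha_{t,x}(\RR\times\RR^2)$ which has a family of pulses.
\end{assumption}

The abstract result is the following.

\begin{theorem}\label{t:abstract}
Under Assumption~\ref{a:pulses} there is a divergence-free field $\tilde\bb\in C^\alpha_{t,x}$, supported in $\RR\times[0,1]^2$, with the following property. For every $\beta\in(0,\beta')$ and every compactly supported, non-negative $E\in C^\gamma(\RR)$ there is a continuous solution $u$ of $\d_tu+\div(u\tilde\bb)=0$, supported in $\RR\times[0,1]^2$, such that $\En(t)=E(t)$ for all $t$ and
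\[
\sup_t\|u(t)\|_{C^\beta}\le C\|E\|_{C^\gamma}^{1/2},
\]
where $C$ does not depend on $E$.
\end{theorem}

\subsection{Analytic preliminaries}

\begin{lemma}\label{l:sum}
Let $0<\theta<\theta'\le1$ and $r_k=r^k$ with $0<r<1$. If $|g_k|\le a\,r_k^\theta$ and $[g_k]_{\theta'}\le A\,r_k^{\theta-\theta'}$ for all $k\ge0$, then $[\sum_kg_k]_\theta\le C(r,\theta,\theta')\,a^{1-\theta/\theta'}A^{\theta/\theta'}$.
\end{lemma}

\begin{proof}
To estimate $\sum_k|g_k(x)-g_k(y)|$, use the first bound when $r_k\le(A/a)^{1/\theta'}|x-y|$ and the second one otherwise. Both sums are geometric.
\end{proof}

Let $\omega$ be a standard mollifier supported in $B_1$, and denote mollification in space at scale $\eps$ by a subscript $\eps$. If $(\bb,u)$ solves \eqref{continuity} and \eqref{div-free}, then
\begin{equation}\label{mollified}
\d_tu_\eps+\bb_\eps\cdot\nabla u_\eps=-\div R_\eps,\qquad R_\eps:=(u\bb)_\eps-u_\eps\bb_\eps.
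\end{equation}
We recall the estimates of \cite{CET}, valid for $0\le\theta,\theta'\le1$:
\begin{equation}\label{CET}
|(fg)_\eps-f_\eps g_\eps|\le C[f]_\theta[g]_{\theta'}\,\eps^{\theta+\theta'},\qquad|\nabla f_\eps|\le C[f]_\theta\,\eps^{\theta-1}.
\end{equation}
The next lemma is a bilinear version of Isett's argument \cite{Is1}. It holds in any dimension.

\begin{lemma}\label{l:bilinear}
Let $0<\beta<(1-\alpha)/2$, and let $\bb$ be bounded and divergence-free with $[\bb(t)]_\alpha\le B$. Let $u,v$ be solutions of \eqref{continuity} supported in $\RR\times B_R$, with $[u(t)]_\beta\le U$ and $[v(t)]_\beta\le V$. Then the function $t\mapsto\langle u(t),v(t)\rangle$ satisfies
\[
[\langle u,v\rangle]_{2\beta/(1-\alpha)}\le C(d,B,R)\,UV.
\]
\end{lemma}

\begin{proof}
Let $\eps\le1$. By \eqref{CET},
\[
|\langle u,v\rangle-\langle u_\eps,v_\eps\rangle|=\Big|\int\big((uv)_\eps-u_\eps v_\eps\big)\,dx\Big|\le CUV\eps^{2\beta}.
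\]
Writing \eqref{mollified} for $u$ and for $v$, with commutators $R^u_\eps$ and $R^v_\eps$, we get
\[
\Big|\frac d{dt}\langle u_\eps,v_\eps\rangle\Big|=\Big|\int\big(R^u_\eps\cdot\nabla v_\eps+R^v_\eps\cdot\nabla u_\eps\big)\,dx\Big|\le CUV\eps^{\alpha+2\beta-1}.
\]
To compare two times with $|t-s|\le1$, take $\eps=|t-s|^{1/(1-\alpha)}$. For $|t-s|>1$ it suffices to note that $|u|\le CU$ and $|v|\le CV$.
\end{proof}

Applied with the exponent $\beta'$, the lemma shows that in Definition~\ref{d:pulses}
\begin{equation}\label{psi}
\|\psi_k\|_{C^{\gamma'}}\le C\quad\text{uniformly in }k.
\end{equation}

\subsection{Approximation of the profile}

Let $\bb$ be as in Assumption~\ref{a:pulses}. We have $\bb=\nabla^\perp\Psi$ with $\Psi(t,x)=\int_0^1\bb(t,sx)\cdot x^\perp ds$. Multiplying $\Psi$ by a cut-off function equal to $1$ on $B_{C_0+1}$, we may assume that $\bb$ is supported in $\RR\times B_{C_0+2}$. For each integer $N$ coprime to $T$, choose points $x_{i,m}$, $0\le i,m<N$, such that the balls $B_{C_0+2}(x_{i,m})$ are disjoint, and set
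\[
\bb_N(t,x):=\sum_{i,m}\bb(t-i/N,\,x-x_{i,m}).
\]
Let $\mathscr F$ be the set of compactly supported functions $F\colon\RR\to[0,2]$ with $[F]_\gamma\le2$.

\begin{lemma}[Approximation lemma]\label{l:approx}
For every $\beta\in(0,\beta')$ there are $N$ and a map $\mathscr F\ni F\mapsto u[F]$, continuous for the uniform norms, such that:
\begin{itemize}
\item $u[F]$ is a continuous solution for the field $\bb_N$, supported in the union of the balls above, and $\sup_t\|u[F](t)\|_{C^\beta}$ is bounded independently of $F$;
\item the error $g[F](t):=\|u[F](t)\|_{L^2}^2-F(t)$ satisfies
\[
|g[F]|\le F/2\qquad\text{and}\qquad[g[F]]_\gamma\le1.
\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1.} Put $\hat F_{-1}:=0$ and, for $k\ge0$,
\[
\hat F_k(t):=\Big(\inf_s\big\{F(s)+\tau_k^{\gamma-1}|t-s|\big\}-\tau_k^\gamma\Big)_+,\qquad F_k:=\hat F_k-\hat F_{k-1}.
\]
The sequence $\hat F_k$ is non-decreasing. Moreover $F-C\tau_k^\gamma\le\hat F_k\le F$, because $2h^\gamma-\tau_k^{\gamma-1}h\le C\tau_k^\gamma$ for $h\ge0$. Hence $F=\sum_kF_k$ and
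\begin{equation}\label{Fk}
0\le F_k\le C\tau_k^\gamma,\qquad\Lip F_k\le2\tau_k^{\gamma-1},\qquad F_k(t)>0\ \Rightarrow\ F(t)>\tau_k^\gamma.
\end{equation}

\emph{Step 2.} We shall choose first an integer $p\ge0$ and then $N$. Constants $C$ depend on neither, and constants $C_p$ do not depend on $N$. For given $k$ write $\tau:=\tau_{k+p}$ and $\psi:=\psi_{k+p}$, let $m$ be the residue of $k$ modulo $N$, and define
\[
u_{k,i}(t,x):=\sum_{j\in\ZZ}\Big(\frac{F_k(i/N+j\tau)}N\Big)^{1/2}v_{k+p,j}(t-i/N,\,x-x_{i,m}).
\]
At each time at most one term of this sum is non-zero. Therefore
\begin{equation}\label{uki}
|u_{k,i}|\le CN^{-1/2}\ell_k^\beta,\qquad[u_{k,i}(t)]_{\beta'}\le C_pN^{-1/2}\ell_k^{\beta-\beta'}.
\end{equation}
The series $u[F]:=\sum_k\sum_{i=0}^{N-1}u_{k,i}$ converges uniformly, and uniformly with respect to $F$. Each term depends continuously on $F$, and Lemma~\ref{l:sum} gives the $C^\beta$ bound. This proves the continuity of the map and the first assertion.

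\emph{Step 3.} Terms located in different balls are orthogonal, so $\|u[F]\|_{L^2}^2=\sum_k(\En_k+\mathscr C_k)$, where
\[
\En_k:=\sum_i\|u_{k,i}\|_{L^2}^2,\qquad\mathscr C_k:=2\sum_i\Big\langle u_{k,i},\sum_{k'<k,\ k'\equiv k\ (\mathrm{mod}\ N)}u_{k',i}\Big\rangle.
\]
Since $N$ is coprime to $T$, the numbers $i/N+j\tau$ run exactly once through $(\tau/N)\ZZ$. Thus
\[
\En_k(t)=\frac1N\sum_{a\in(\tau/N)\ZZ}F_k(a)\,\psi\Big(\frac{t-a}\tau\Big).
\]
This is a Riemann sum of mesh $1/N$ for $\bar F_k(t):=\int_0^1F_k(t-\tau s)\psi(s)\,ds$. From \eqref{psi} and \eqref{Fk} we obtain
\begin{gather}
|\bar F_k-F_k|\le2T^{-p}\tau_k^\gamma,\qquad\Lip(\bar F_k-F_k)\le4\tau_k^{\gamma-1},\label{err1}\\
|\En_k-\bar F_k|\le CN^{-\gamma'}\tau_k^\gamma,\qquad[\En_k-\bar F_k]_{\gamma'}\le C_p\tau_k^{\gamma-\gamma'}.\label{err2}
\end{gather}
Next we apply Lemma~\ref{l:bilinear}, with the exponent $\beta'$, in each ball separately. By \eqref{uki}, the $i$-th term of $\mathscr C_k$ has $C^{\gamma'}$ seminorm at most
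\[
C_pN^{-1}\ell_k^{\beta-\beta'}\ell_{k-N}^{\beta-\beta'}=C_pN^{-1}\,T^{-N(\gamma'-\gamma)/2}\,\tau_k^{\gamma-\gamma'}.
\]
This term vanishes on $i/N+\tau\ZZ$. Hence
\begin{equation}\label{err3}
|\mathscr C_k|\le C_pT^{-N(\gamma'-\gamma)/2}\tau_k^\gamma,\qquad[\mathscr C_k]_{\gamma'}\le C_p\tau_k^{\gamma-\gamma'}.
\end{equation}

\emph{Step 4.} We have $g[F]=\sum_kg_k$ with $g_k:=\En_k+\mathscr C_k-F_k$. By \eqref{err1}--\eqref{err3} and Lemma~\ref{l:sum},
\[
|g_k|\le(2T^{-p}+\eta_N)\tau_k^\gamma,\qquad[g[F]]_\gamma\le CT^{-p(1-\gamma)}+C_p\,\eta_N^{1-\gamma/\gamma'},
\]
where $\eta_N\to0$ as $N\to\infty$ for fixed $p$. Furthermore $g_k(t)=0$ unless $F_k(a)>0$ for some $a\in[t-\tau,t]$. In that case \eqref{Fk} gives $F(t)\ge\tau_k^\gamma-2\tau^\gamma\ge\tau_k^\gamma/2$, provided that $p$ is large. Summing over these $k$ only, we find $|g[F](t)|\le C(T^{-p}+\eta_N)F(t)$. It remains to take $p$ large and then $N$ large.
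\end{proof}

\subsection{Proof of Theorem~\ref{t:abstract}}

\begin{proof}[Proof of Theorem~\ref{t:abstract}]
Since the equation is linear, we may assume $\|E\|_{C^\gamma}=1$. The set
\[
\mathscr K:=\{F:\ 0\le F\le2E,\ [F]_\gamma\le2\}\subset\mathscr F
\]
is convex, and compact in the uniform norm. By Lemma~\ref{l:approx} the map $F\mapsto E-g[F]$ is continuous and sends $\mathscr K$ into itself. Schauder's theorem gives a fixed point $F$, and the energy of $u[F]$ is $F+g[F]=E$.

To obtain a single field, note that for $0<\lambda\le1$ the transformation
\begin{equation}\label{shrink}
(\bb,u)\mapsto\Big(\lambda\bb\big(t,\tfrac{x-x_0}\lambda\big),\ \lambda^{-1}u\big(t,\tfrac{x-x_0}\lambda\big)\Big)
\end{equation}
preserves the equations and the energy, and multiplies the $C^\alpha_{t,x}$ norm of $\bb$ by at most $\lambda^{1-\alpha}$. We use it to move the countably many fields $\bb_N$ into disjoint subsquares of $[0,1]^2$, with summable norms, and we let $\tilde\bb$ be their sum.
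\end{proof}

\section{The critical exponent}\label{critical}

\begin{theorem}\label{t:critical}
Let $0\le\alpha<1$ and $\beta=(1-\alpha)/2$, and let $I$ be a bounded open interval. Suppose that $u\in L^\infty(I\times\RR^d)$ and $\bb$ solve \eqref{continuity} and \eqref{div-free}, that $[u(t)]_\beta<\infty$ for a.e.~$t$, and that
\begin{equation}\label{crit}
\int_I\|\bb(t)\|_{C^\alpha}\big(1+[u(t)]_\beta^2\big)\,dt<\infty.
\end{equation}
Then $u$ is renormalized. If $u$ is compactly supported in space, or if $u$ and $\bb$ are periodic in space and the energy is taken over a period, then $\En$ is constant on $\bar I$.
\end{theorem}

Condition \eqref{crit} holds if $\bb\in L^p_tC^\alpha_x$ and $u\in L^q_tC^\beta_x$ with $1/p+2/q\le1$. The idea behind the proof is as follows. A constant rate of dissipation would make the values of $u$ along backward trajectories behave like a Brownian motion. Its increments have Gaussian tails, whereas critical regularity bounds them by $C|t-s|^{1/2}$. We detect this conflict by looking at $e^{\lambda u}$ for large $\lambda$.

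The integrability of the dissipation at critical regularity was observed, for the Euler equations, in \cite{Is2}. Zooming in along the flow of the mollified field is a device from \cite{CV}, and averages over such moving cylinders are also used in \cite{Huy}.

\begin{proof}
\emph{Step 1.} Let $m(t):=[u(t)]_\beta$. The function $w:=\|\bb\|_{C^\alpha}+(1+m^2)^{-1}$ is integrable and positive a.e. Taking $\int^tw$ as a new time variable and replacing $\bb$ by $\bb/w$, we may assume that
\[
\|\bb(t)\|_{C^\alpha}\le1,\qquad m\in L^2(I).
\]
Set $D_\eps:=-R_\eps\cdot\nabla u_\eps$. By \eqref{mollified}, for every $H\in C^2(\RR)$,
\begin{equation}\label{Heps}
\d_tH(u_\eps)+\div\big(H(u_\eps)\bb_\eps+H'(u_\eps)R_\eps\big)=-H''(u_\eps)D_\eps.
\end{equation}
By \eqref{CET} we have $|D_\eps|\le Cm(t)^2$. Along a subsequence, $D_\eps/(1+m^2)$ therefore converges weakly$^*$ in $L^\infty$ to a limit, which we write as $D/(1+m^2)$. Passing to the limit in \eqref{Heps}, we get
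\begin{equation}\label{defect}
\d_tH(u)+\div(H(u)\bb)=-H''(u)D\qquad\text{for all }H\in C^2(\RR),
\end{equation}
with one and the same $D\in L^1_{\mathrm{loc}}$. In the compactly supported or periodic case, integrating \eqref{Heps} with $H(z)=z^2$ also gives $\En(t_2)-\En(t_1)=-2\int_{t_1}^{t_2}\!\int D$ for all $t_1,t_2\in\bar I$. So it suffices to prove that $D=0$ a.e.

\emph{Step 2.} Extend $\bb$, $D$ and $m$ by zero outside $I$. For $\ell>0$ let $\tau:=\ell^{1-\alpha}=\ell^{2\beta}$. Let $\xi_\ell(s;t,x)$ be the position at time $t+\tau s$ of the trajectory of the mollified field $\bb_\ell$ which passes through $x$ at time $t$. Define
\[
A_\ell f(t,x):=\int_{-1}^1\int_{B_2}\big|f\big(t+\tau s,\,\xi_\ell(s;t,x)+\ell y\big)-f(t,x)\big|\,dy\,ds.
\]
For fixed $(s,y)$, the map $(t,x)\mapsto(t+\tau s,\xi_\ell(s;t,x)+\ell y)$ preserves the Lebesgue measure and moves points by at most $2(\tau+\ell)$. Approximating by continuous functions, we see that $A_\ell f\to0$ in $L^1_{\mathrm{loc}}$ for every $f\in L^1_{\mathrm{loc}}$. Hence along some sequence $\ell\to0$ we have $A_\ell D\to0$ and $A_\ell m\to0$ at a.e.~point.

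Suppose that $(t_0,x_0)\in I\times\RR^d$ is such a point, with $m_0:=m(t_0)<\infty$ and $D_0:=D(t_0,x_0)\ne0$. Reversing time changes the signs of $\bb$ and $D$, so we may assume $D_0>0$.

\emph{Step 3.} Write $\xi(s):=\xi_\ell(s;t_0,x_0)$ and $t=t_0+\tau s$. On $(0,1)\times B_2$ consider
\begin{gather*}
U(s,y):=\ell^{-\beta}\big(u(t,\xi(s)+\ell y)-c_\ell\big),\qquad D^\ell(s,y):=D(t,\xi(s)+\ell y),\\
\mathbf B(s,y):=\ell^{-\alpha}\big(\bb(t,\xi(s)+\ell y)-\bb_\ell(t,\xi(s))\big),\qquad m^\ell(s):=m(t),
\end{gather*}
where $c_\ell$ is a constant. Then $\div\mathbf B=0$, $|\mathbf B|\le3$ and $[U(s)]_\beta\le m^\ell(s)$. By Step~2, $D^\ell\to D_0$ and $m^\ell\to m_0$ in $L^1$. Since $\tau\ell^{-2\beta}=1$, equation \eqref{defect} becomes
\begin{equation}\label{rescaled}
\d_sH(U)+\div(H(U)\mathbf B)=-H''(U)D^\ell\qquad\text{for all }H\in C^2(\RR).
\end{equation}
The average $\bar U(s):=\int U(s,y)\omega(y)\,dy$ satisfies $\bar U'=\int(U-\bar U)\,\mathbf B\cdot\nabla\omega\,dy$, so that $|\bar U'|\le Cm^\ell$. We choose $c_\ell$ so that $\bar U(0)=0$, and obtain
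\[
|U(s,y)|\le C\big(m^\ell(s)+\|m^\ell\|_{L^1(0,1)}\big).
\]
Thus, for $M:=C(2m_0+1)$, the measure of $\{|U|>M\}$ tends to zero as $\ell\to0$.

\emph{Step 4.} Let $h$ be smooth with bounded derivatives, $|h|\le M+1$, and $h(z)=z$ for $|z|\le M$. For $\lambda>0$ take $H=e^{\lambda h}$. Then $H''=\lambda^2H$ on $[-M,M]$, and so
\[
|H''(U)D^\ell-\lambda^2D_0H(U)|\le C_\lambda\big(|D^\ell-D_0|+\mathbf 1_{\{|U|>M\}}\big)\to0\quad\text{in }L^1.
\]
Let $\zeta$ be smooth and non-increasing, equal to $1$ on $(-\infty,3/2]$ and to $0$ on $[2,\infty)$. For $0\le s\le1/3$ the function $\phi(s,y):=\zeta(|y|+3s)$ equals $1$ on $B_{1/2}$, vanishes outside $B_2$, and satisfies $\d_s\phi+\mathbf B\cdot\nabla\phi\le0$. By \eqref{rescaled}, the function $Y(s):=\int H(U)\phi\,dy$ agrees a.e.\ with an absolutely continuous function such that
\[
Y'\le-\lambda^2D_0Y+r_\ell,\qquad r_\ell\to0\ \text{ in }L^1(0,1/3).
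\]
On the other hand, $|B_{1/2}|e^{-\lambda(M+1)}\le Y\le|B_2|e^{\lambda(M+1)}$. Using Gronwall's inequality and letting $\ell\to0$, we arrive at
\[
|B_{1/2}|\,e^{-\lambda(M+1)}\le|B_2|\,e^{\lambda(M+1)-\lambda^2D_0/3}.
\]
This is false for large $\lambda$. Hence $D=0$ a.e.
\end{proof}

\begin{corollary}\label{c:AD}
Let $0\le\alpha<1$, $\alpha+2\beta=1$ and $1/p+2/q\le1$. On the torus, let $\bb\in L^p(0,1;C^\alpha)$ be divergence-free, and let $u^\kappa$ solve
\[
\d_tu^\kappa+\div(u^\kappa\bb)=\kappa\Delta u^\kappa,\qquad u^\kappa(0)=u_0\in L^\infty.
\]
If $u^\kappa$ is bounded in $L^q(0,1;C^\beta)$ along a sequence $\kappa\to0$, then $\kappa\int_0^1\|\nabla u^\kappa\|_{L^2}^2\,dt\to0$ along this sequence.
\end{corollary}

\begin{proof}
Every subsequence has a further subsequence which converges, weakly in $L^2$ at each time, to a bounded solution $u\in L^q(0,1;C^\beta)$ of \eqref{continuity} with $u(0)=u_0$. By Theorem~\ref{t:critical},
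\[
\|u_0\|_{L^2}=\|u(1)\|_{L^2}\le\liminf\|u^\kappa(1)\|_{L^2}.
\]
The claim follows from $2\kappa\int_0^1\|\nabla u^\kappa\|_{L^2}^2\,dt\le\|u_0\|_{L^2}^2-\|u^\kappa(1)\|_{L^2}^2$.
\end{proof}

\begin{remark}
Theorem~\ref{t:critical} also applies to active scalars on the torus whose velocity is obtained from $u$ by a singular integral bounded on $C^{1/3}$, such as the surface quasi-geostrophic and the incompressible porous media equations. Their bounded solutions in $L^3_tC^{1/3}_x$ are renormalized. For exponents larger than $1/3$ see \cite{AW}.
\end{remark}

\section{Application to the continuity equation}\label{application}

We call $(\bb,u)$ an \emph{$(\alpha,\beta)$-pair} if $\bb\in L^\infty_tC^\alpha_x$ and $u\in L^\infty_tC^\beta_x$ have compact support in $\RR\times\RR^d$ and solve \eqref{continuity} and \eqref{div-free} in the sense of distributions.

\begin{theorem}\label{t:main}
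Let $d\ge2$, $0<\alpha<1$, $0\le\beta\le1$ and $\gamma:=2\beta/(1-\alpha)$. Let $E\colon\RR\to[0,\infty)$ have compact support. There is an $(\alpha,\beta)$-pair with
\[
\int_{\RR^d}u^2(t,x)\,dx=E(t)\qquad\text{for every }t\in\RR
\]
if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $\gamma=0$ and $E$ is bounded and lower semicontinuous;
\item[(ii)] $0<\gamma<1$ and $E\in C^\gamma(\RR)$;
\item[(iii)] $\gamma\ge1$ and $E\equiv0$.
\end{enumerate}
In cases \textup{(i)} and \textup{(ii)} one can take $\bb\in C^\alpha_{t,x}$, and if $E\not\equiv0$ there are infinitely many such $u$ for this $\bb$. In case \textup{(ii)} the field can be chosen to depend only on $d$, $\alpha$ and a bounded interval containing the support of $E$.
\end{theorem}

\begin{remark}
The profiles of \cite{CGSW} satisfy (i). The necessity of (i) does not use any regularity of $\bb$. Hence bounded pairs attain a profile for a.e.\ time exactly when it agrees a.e.\ with a function as in (i). This excludes, for instance, the characteristic function of a Cantor set of positive measure.
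\end{remark}

\begin{remark}
Cases (i) and (iii) remain valid for $\alpha=0$, but (ii) does not. Indeed, for a $(0,\beta)$-pair with $0<\beta<1/2$, continuity of translations in $L^1$ gives $\|R_\eps\|_{L^1_{t,x}}=o(\eps^\beta)$. The proof of Lemma~\ref{l:bilinear} then yields
\[
\int|\En(t+h)-\En(t)|\,dt\le C\eps^{2\beta}+h\,o(\eps^{2\beta-1}).
\]
Taking $\eps$ to be a small multiple of $h$, we see that the left-hand side is $o(h^{2\beta})$, which fails for profiles of Weierstrass type in $C^{2\beta}$. By (ii), every profile with a H\"older exponent larger than $2\beta$ is still attained. We do not determine the exact class for $\alpha=0$.
\end{remark}

We now verify Assumption~\ref{a:pulses}. Fix $0<\alpha<1$, $0<\beta'<(1-\alpha)/2$ and an integer $n\ge1/(1-\alpha)$. Let $T$ be a large multiple of $7$, and put
\[
\Lambda:=\ell_k/\ell_{k+1}=T^{1/(1-\alpha)},\qquad K:=\Lambda/\sqrt T,\qquad\text{so that}\quad\sqrt T\le K\le\Lambda\le T^n.
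\]
Until the end of the proof of Lemma~\ref{l:pulses}, constants $C,C_1,C_2$ are independent of $T$, while $C_T$ may depend on $T$. None of them depends on the level $k$. For a diffeomorphism $\Phi$ and a vector field $V$ we write $\Phi_*V:=(D\Phi\,V)\circ\Phi^{-1}$. If $\Phi$ preserves area, then $\div\Phi_*V=(\div V)\circ\Phi^{-1}$.

\medskip

A \emph{slot of level $k\ge0$} is an interval $[j\tau_k,(j+1)\tau_k]$ with $j\in\ZZ$. Its \emph{children} are the $T$ slots of level $k+1$ contained in it. Cut each slot into seven equal parts, and call the second, fourth and sixth part its \emph{pauses}, numbered $\nu=1,2,3$. Every pause is a union of children.

Let $e_k:=(1,0)$ for even $k$ and $e_k:=(0,1)$ for odd $k$. Fix smooth $1$-periodic functions $h_1,h_2,h_3$ with values in $[0,1]$, vanishing near $\ZZ$, such that $h_\nu=\delta_{\nu\mu}$ on $[\frac{2\mu-1}7,\frac{2\mu}7]$ for $\mu=1,2,3$. Define the area-preserving shears
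\[
S_k(t)(x):=x+K\ell_k\sum_{\nu=1}^3h_\nu\Big(\frac t{\tau_k}\Big)\sin\Big(\frac{x\cdot e_{k+1}}{\ell_k}+\frac{2\pi\nu}3\Big)e_k.
\]
They form the flow of the divergence-free field $\sigma_k(t,x):=\d_tS_k(t)(x)$. Near the endpoints of the slots of level $k$ the map $S_k(t)$ is the identity, and during their pauses $\sigma_k=0$.

A slot of level $k$ is \emph{active} if $k\ge n$ and it lies in a pause of a slot of level $k-i$ for each $i=1,\dots,n$. Note that a child of an active slot is active exactly when it lies in one of the pauses of that slot. The \emph{root} of an active slot $I$ is the slot reached from $I$ by passing to the parent for as long as the parent is active.

We define fields $\ww_k$ and $\bb^k:=\sum_{j\le k}\ww_j$ inductively. Outside the active slots of level $k$ we set $\ww_k:=0$. Let $I$ be an active slot of level $k$, with root $I^*$ of level $p\le k$. Let $\Phi_t$, $t\in I^*$, be the flow of $\bb^{p-1}$ starting at the left endpoint of $I^*$. We call $\Phi$ the \emph{frame} of $I$, and we set
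\[
\ww_k(t):=(\Phi_t)_*\sigma_k(t)\qquad\text{for }t\in I.
\]
Each $\ww_j$ is divergence-free and vanishes during the pauses of level $j$. Consequently
\begin{equation}\label{quiet}
\bb^{k-1}=\bb^{p-1}\ \text{ on }I,\qquad\bb^{p-1}=\bb^{p-n-1}\ \text{ on }I^*.
\end{equation}

\begin{lemma}\label{l:field}
If $T$ is large, then every frame satisfies $|D\Phi_t^{\pm1}|\le2$, and $\bb^k$ converges uniformly to a divergence-free field $\bb\in C^\alpha_{t,x}$.
\end{lemma}

\begin{proof}
Let $\Sigma(r):=\{z\in\mathbb C^2:|\IM z|<r\}$. Choose $C_1$ such that $|\sigma_k|\le\frac12C_1K\ell_k/\tau_k$ on $\Sigma(4\ell_k)$. We show by induction that $\ww_k(t)$ extends holomorphically to $\Sigma(2\ell_k)$, with
\begin{equation}\label{wk}
|\ww_k|\le C_1K\ell_k/\tau_k\quad\text{on }\Sigma(2\ell_k).
\end{equation}
Assume this for the levels below $k$. Let $I$, $I^*$, $p$ be as above and let $j:=p-n-1$. By Cauchy's estimates, $|D\bb^j|\le L:=CC_1K/\tau_j$ on $\Sigma(\ell_j)$. Since $\bb^j$ is real on $\RR^2$, also $|\IM\bb^j(t,z)|\le L|\IM z|$ there. For large $T$ we have
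\[
L\tau_p=CC_1KT^{-n-1}\le CC_1/T\le\log2.
\]
By \eqref{quiet} and Gronwall's inequality, the maps $\Phi_t^{\pm1}$, $t\in I^*$, are therefore holomorphic on $\Sigma(\ell_j/2)$, where they satisfy
\[
|\IM\Phi_t^{\pm1}(z)|\le2|\IM z|,\qquad|D\Phi_t^{\pm1}|\le2.
\]
As $8\ell_k\le\ell_j$, the map $\Phi_t^{-1}$ sends $\Sigma(2\ell_k)$ into $\Sigma(4\ell_k)\subset\Sigma(\ell_j/2)$. This proves \eqref{wk}.

On $\RR^2$ we deduce that $|\ww_k|\le C_T\ell_k^\alpha$ and $|D\ww_k|\le C_T\ell_k^{\alpha-1}$. On an active slot, \eqref{quiet} gives
\[
\d_t\ww_k=(\Phi_t)_*\d_t\sigma_k+(\ww_k\cdot\nabla)\bb^{k-1}-(\bb^{k-1}\cdot\nabla)\ww_k,
\]
and $\ww_k$ vanishes near the endpoints of the slot. Hence $|\d_t\ww_k|\le C_T\ell_k^{\alpha-1}$ as well. We conclude by Lemma~\ref{l:sum}.
\end{proof}

Put $Z^k_t:=\Phi_t\circ S_k(t)\circ\Phi_t^{-1}$ on each active slot of level $k$, where $\Phi$ is the frame of that slot, and $Z^k_t:=\mathrm{id}$ at all other times. By Lemma~\ref{l:field},
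\begin{equation}\label{Z}
\Lip(Z^k_t)^{\pm1}\le CK,\qquad|(Z^k_t)^{\pm1}(x)-x|\le CK\ell_k.
\end{equation}
If $\d_tX_t=\bb^{k-1}(t,X_t)$, then $Z^k_t\circ X_t$ solves the same equation with $\bb^k$ in place of $\bb^{k-1}$. Indeed, on an active slot $\Phi_t^{-1}\circ X_t$ does not depend on $t$ by \eqref{quiet}, and $\Phi_t\circ S_k(t)$ has velocity $\bb^{k-1}+\ww_k$.

\begin{lemma}\label{l:pulses}
If $T$ is large, then the field $\bb$ has a family of pulses. Hence Assumption~\ref{a:pulses} holds.
\end{lemma}

\begin{proof}
We construct the pulse associated with a slot $J=[j\tau_r,(j+1)\tau_r]$. Let $q:=r+n+1$.

\emph{Step 1.} Starting from $J$, pass $n+1$ times to the first child in the first pause. This gives a slot $I^+$ of level $q$. Let $I^-$ be the next slot of level $q$, and let $W:=I^+\cup I^-$. Both slots lie in the same pause of an active parent, so they are active and have the same frame $\Phi$.

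Let $\DD_q:=\{I^+,I^-\}$, and let $\DD_{k+1}$ consist of the children lying in the pauses of the slots in $\DD_k$. All these slots are active, with frame $\Phi$. For $t\in W$ define
\[
X^{q-1}_t:=\Phi_t,\qquad X^k_t:=Z^k_t\circ X^{k-1}_t\quad(k\ge q).
\]
These maps preserve area and satisfy $\d_tX^k_t=\bb^k(t,X^k_t)$. For $I\in\DD_k$ the map $A_I:=S_{k-1}(t)\circ\dots\circ S_q(t)$ does not depend on $t\in I$; for $k=q$ it is the identity. By the definition of $Z^q,\dots,Z^{k-1}$,
\begin{equation}\label{XA}
X^{k-1}_t=\Phi_t\circ A_I\qquad\text{for }t\in I\in\DD_k.
\end{equation}

\emph{Step 2.} To each $I\in\DD_k$ we attach a flux $\rho_Ie_k$ and its divergence $f_I:=\div(\rho_Ie_k)$. Fix a non-zero $\eta\in C_c^\infty(B_1)$ and set
\[
\rho_{I^\pm}(x):=\pm\frac{\ell_r}{\tau_q}\,\eta(x)\sin\frac{x\cdot e_q}{\ell_r}.
\]
Let $I\in\DD_k$. Denote by $S_{k,\nu}$ the value of $S_k(t)$ during the $\nu$-th pause, and put $c_\nu(x):=\cos(x\cdot e_{k+1}/\ell_k+2\pi\nu/3)$. For every child $I'$ in the $\nu$-th pause of $I$ define
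\[
\rho_{I'}=\rho_{I,\nu}:=-\frac{14}{3K}\,(c_\nu\rho_I)\circ S_{k,\nu}^{-1}.
\]
Since $DS_{k,\nu}=\mathrm{Id}+Kc_\nu\,e_k\otimes e_{k+1}$, we have
\[
(S_{k,\nu}^{-1})_*(\rho_{I,\nu}e_{k+1})=-\frac{14}{3K}\,c_\nu\rho_I\,(e_{k+1}-Kc_\nu e_k).
\]
Using $\sum_\nu c_\nu=0$ and $\sum_\nu c_\nu^2=3/2$, we obtain the exact identity
\begin{equation}\label{split}
\frac17\sum_{\nu=1}^3(S_{k,\nu}^{-1})_*(\rho_{I,\nu}e_{k+1})=\rho_Ie_k.
\end{equation}

Let $M_k$ be the maximum of $\ell_{k-1}^i\|\nabla^i\rho_I\|_\infty$ over $I\in\DD_k$ and $i=0,1,2$. Then $M_q\le C_T\ell_q/\tau_q$. We have $|DS_{k,\nu}^{-1}|\le2K$, $|D^2S_{k,\nu}^{-1}|\le K/\ell_k$ and $K\ell_k\le\ell_{k-1}$, so the chain rule gives $M_{k+1}\le CM_k/K$. Since $\Lambda/(KT)=1/\sqrt T$, it follows that
\begin{equation}\label{Mk}
\frac{\tau_kM_k}{\ell_k}\le C_T\,\delta^{k-q},\qquad\delta:=\frac{C_2}{\sqrt T},
\end{equation}
where $C_2$ is a sufficiently large constant. Also $M_k\to0$ if $T$ is large.

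\emph{Step 3.} For $k\ge q$ define $G^k(t,x)$, $t\in W$, by requiring that $G^k=0$ at the left endpoint of $W$ and that
\[
\d_tG^k=f_I\circ A_I\ \text{ on each }I\in\DD_k,\qquad\d_tG^k=0\ \text{ at all other times}.
\]
For a child $I'$ in the $\nu$-th pause of $I\in\DD_k$ we have $A_{I'}=S_{k,\nu}\circ A_I$, and each pause occupies one seventh of $I$. Taking the divergence of \eqref{split}, we see that $G^{k+1}$ and $G^k$ have the same increment over $I$. Hence
\begin{equation}\label{same}
G^{k+1}=G^k\quad\text{outside the interiors of the slots in }\DD_k.
\end{equation}
In particular every $G^k$ vanishes at the right endpoint of $W$, because $G^q$ does. By induction, $f_I\circ A_I$ and $G^k(t)$ are supported in $B_1$.

Set $v^k(t):=G^k(t)\circ(X^{k-1}_t)^{-1}$ for $t\in W$, and $v^k(t):=0$ otherwise. These functions are continuous and, by \eqref{Z}, supported in $W\times B_{C_T}$. By \eqref{XA},
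\begin{equation}\label{forced}
\d_tv^k+\div(v^k\bb^{k-1})=\div P^k,\qquad|P^k|\le2M_k,
\end{equation}
where $P^k:=(\Phi_t)_*(\rho_Ie_k)$ on $I\in\DD_k$ and $P^k:=0$ at all other times.

\emph{Step 4.} We have
\[
v^{k+1}=(v^k+\theta^k)\circ(Z^k_t)^{-1},\qquad\theta^k:=(G^{k+1}-G^k)\circ(X^{k-1}_t)^{-1}.
\]
By \eqref{same}, $\theta^k$ vanishes outside the slots in $\DD_k$. For $t\in I\in\DD_k$, by \eqref{XA}, the function $\theta^k(t)\circ\Phi_t$ is a linear combination of $f_I$ and the three functions $\div(\rho_{I,\nu}e_{k+1})\circ S_{k,\nu}$, with coefficients of size at most $\tau_k$. Using $KM_{k+1}\le CM_k$ and \eqref{Mk}, we get
\[
|\theta^k|+\ell_k|\nabla\theta^k|\le C\tau_kM_k/\ell_k\le C_T\delta^{k-q}.
\]
Let $L_k:=\ell_k\sup|\nabla v^k|$. Then $L_q+\sup|v^q|\le C_T$. By \eqref{Z} and $K/\Lambda=1/\sqrt T$,
\[
L_{k+1}\le\delta\big(L_k+C_T\delta^{k-q}\big),\qquad|v^{k+1}-v^k|\le CKL_k+C_T\delta^{k-q}.
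\]
Therefore $L_k+\sup|v^{k+1}-v^k|\le C_T(2\delta)^{k-q}$.

Since $\gamma'<1$, we can fix $T$ so large that $2\delta\le T^{-\gamma'/2}=\Lambda^{-\beta'}$. Then
\[
|v^{k+1}-v^k|+\ell_k|\nabla(v^{k+1}-v^k)|\le C_T(\ell_k/\ell_q)^{\beta'}.
\]
So $v^k$ converges uniformly to a continuous function $v$ with $|v|\le C_T$. By Lemma~\ref{l:sum}, $[v(t)]_{\beta'}\le C_T\ell_r^{-\beta'}$. Letting $k\to\infty$ in \eqref{forced}, we find that $v$ solves \eqref{continuity}.

\emph{Step 5.} Since $X^{k-1}_t$ preserves area, $\int v^2(t)\,dx=\lim_k\int G^k(t)^2\,dx$ for $t\in W$. The definition of $G^k$ does not involve the frame, and replacing $J$ by another slot of level $r$ only translates $G^k$ in time. Hence $\int v^2(t)\,dx=\psi_r(t/\tau_r-j)$ for a function $\psi_r$ which does not depend on $j$.

At the common endpoint of $I^+$ and $I^-$ we have $G^k=\tau_qf_{I^+}$ for all $k$, by \eqref{same}. The square of the $L^2$ norm of this function is positive and tends to $\frac12\int\eta^2$ as $r\to\infty$. So $\max\psi_r$ is bounded below uniformly in $r$. By Lemma~\ref{l:bilinear} we have $[\psi_r]_{\gamma'}\le C_T$, and therefore $\int\psi_r$ is bounded below as well. The functions $v_{r,j}:=v/(\int\psi_r)^{1/2}$ form a family of pulses.
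\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Necessity.} The energy of a bounded, compactly supported solution is bounded. It is lower semicontinuous because $u$ is weakly continuous in time. This gives (i), and Lemma~\ref{l:bilinear} gives (ii). If $\gamma\ge1$, then $u\in L^\infty_tC_x^{(1-\alpha)/2}$, so $\En$ is constant by Theorem~\ref{t:critical}. Having compact support, it vanishes.

\emph{Sufficiency.} Case (iii) is trivial. For the other two it is enough to treat $d=2$. Indeed, for $d>2$ we write $x=(x_1,x_2,x')$ and pass to $u(t,x_1,x_2)\zeta(x')$ and $(\chi(x')\bb(t,x_1,x_2),0)$, where $\zeta,\chi\in C_c^\infty(\RR^{d-2})$, $\int\zeta^2=1$ and $\chi=1$ on the support of $\zeta$. It is also enough to find one solution. If $(\bb_1,u_1)$ and $(\bb_2,u_2)$ are two spatial translates of a pair with disjoint supports, then all the functions $u_1\cos\vartheta+u_2\sin\vartheta$ are solutions for $\bb_1+\bb_2$ with the same energy.

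\emph{Case \textup{(ii)}.} By Lemma~\ref{l:pulses}, Theorem~\ref{t:abstract} applies for every $\beta'<(1-\alpha)/2$. Take a sequence of such exponents converging to $(1-\alpha)/2$. Using \eqref{shrink}, place the corresponding fields in disjoint subsquares of $[0,1]^2$, with summable norms. Finally multiply their sum by a smooth, compactly supported function of time which equals $1$ on the given interval. This does not affect the solutions, since they vanish whenever $E$ does.

\emph{Case \textup{(i)}.} We may assume $E\le1$. Since $E$ is lower semicontinuous, the bounded set
\[
O:=\{(t,\lambda):0<\lambda<E(t)\}\subset\RR^2
\]
is open. We take a Whitney covering of $O$ for the doubling metric
\[
\varrho\big((t,\lambda),(t',\lambda')\big):=\max\big\{|t-t'|,\,|\lambda-\lambda'|^{1-\alpha}\big\}.
\]
That is, we choose points $z_i=(t_i,\lambda_i)\in O$, with $r_i:=\frac1{10}\dist_\varrho(z_i,O^c)\le1$, such that the $\varrho$-balls $B(z_i,r_i)$ cover $O$ and the balls $B(z_i,r_i/5)$ are disjoint. Each ball $B_i^*:=B(z_i,4r_i)\subset O$ meets at most $N_0=N_0(\alpha)$ of the others, and these have comparable radii. Hence there is a partition of unity $\{\phi_i\}$ on $O$ such that $\phi_i\ge0$ vanishes outside $B(z_i,2r_i)$ and $|\d_t\phi_i|\le C/r_i$.

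Let $a_i:=r_i^{1/(1-\alpha)}$ and $E_i(t):=\int\phi_i(t,\lambda)\,d\lambda$. Then $E_i$ is supported in $[t_i-2r_i,t_i+2r_i]$, and
\[
0\le E_i\le Ca_i,\qquad\Lip E_i\le Ca_i/r_i,\qquad\sum_iE_i(t)=E(t)\quad\text{for every }t.
\]
Assign colours $\mu_i\in\{0,\dots,N_0\}$ so that balls $B_i^*$ of the same colour are disjoint. The boxes
\[
\{(t,x):\ (t,x_1)\in B_i^*,\ \mu_i<x_2<\mu_i+1\}
\]
are then pairwise disjoint and lie in a bounded set. The $i$-th box contains $n_i:=\lfloor1/a_i\rfloor$ disjoint open cylinders of the form $(t_i-4r_i,t_i+4r_i)\times\big(\bar x+(0,a_i)^2\big)$.

The profiles $s\mapsto E_i(t_i+r_is)/(n_ia_i^2)$ are supported in $[-2,2]$ and have uniformly bounded Lipschitz norms. By Theorem~\ref{t:abstract} and a cut-off in time, they are the energies of uniformly bounded continuous solutions $\tilde u_i$ for a single field $\tilde\bb\in C^\alpha_{t,x}$, all supported in $[-3,3]\times[0,1]^2$. In each cylinder of the $i$-th box we set
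\[
u(t,x):=\tilde u_i\Big(\frac{t-t_i}{r_i},\frac{x-\bar x}{a_i}\Big),\qquad\bb(t,x):=a_i^\alpha\,\tilde\bb\Big(\frac{t-t_i}{r_i},\frac{x-\bar x}{a_i}\Big),
\]
and we let $u$ and $\bb$ vanish outside all cylinders.

Since $a_i/r_i=a_i^\alpha$, each piece solves \eqref{continuity} and \eqref{div-free}. By dominated convergence so does $(\bb,u)$. Since $a_i\le r_i$, the pieces of $\bb$ are uniformly bounded in $C^\alpha_{t,x}$. They are non-zero on disjoint sets, so $\bb\in C^\alpha_{t,x}$. For each test function $\varphi(x)$, the finite partial sums of $t\mapsto\langle u(t),\varphi\rangle$ are uniformly Lipschitz by \eqref{continuity}, so $u$ is the weakly continuous representative. Finally, $u$ is bounded and its energy is $\sum_iE_i(t)=E(t)$ for every $t$.
\end{proof}

\begin{thebibliography}{CGSW15}

\bibitem[AW19]{AW}
I.~Akramov and E.~Wiedemann, \emph{Renormalization of active scalar equations}, Nonlinear Anal. \textbf{179} (2019), 254--269.

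\bibitem[Amb04]{Amb}
L.~Ambrosio, \emph{Transport equation and Cauchy problem for $BV$ vector fields}, Invent. Math. \textbf{158} (2004), 227--260.

\bibitem[AV25]{AV}
S.~Armstrong and V.~Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE \textbf{11} (2025).

\bibitem[BSW26]{BSW}
J.~Burczak, L.~Sz\'ekelyhidi, Jr., and B.~Wu, \emph{Scalar anomalous dissipation and optimal regularity via iterated homogenization}, arXiv:2604.13912.

\bibitem[CV10]{CV}
L.~Caffarelli and A.~Vasseur, \emph{Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation}, Ann. of Math. \textbf{171} (2010), 1903--1930.

\bibitem[CL21]{CL}
A.~Cheskidov and X.~Luo, \emph{Nonuniqueness of weak solutions for the transport equation at critical space regularity}, Ann. PDE \textbf{7} (2021).

\bibitem[CCS23]{CCS}
M.~Colombo, G.~Crippa, and M.~Sorella, \emph{Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence}, Ann. PDE \textbf{9} (2023), Paper No.~21.

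\bibitem[CET94]{CET}
P.~Constantin, W.~E, and E.~S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. \textbf{165} (1994), 207--209.

\bibitem[CGSW14]{CGSW}
G.~Crippa, N.~Gusev, S.~Spirito, and E.~Wiedemann, \emph{Non-uniqueness and prescribed energy for the continuity equation}, arXiv:1412.2478.

\bibitem[DRT19]{DRT}
L.~De~Rosa and R.~Tione, \emph{Sharp energy regularity and typicality results for H\"older solutions of incompressible Euler equations}, arXiv:1908.03529.

\bibitem[Dep03]{Dep}
N.~Depauw, \emph{Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan}, C. R. Math. Acad. Sci. Paris \textbf{337} (2003), 249--252.

\bibitem[DL89]{DPL}
R.~J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

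\bibitem[DEIJ22]{DEIJ}
T.~D. Drivas, T.~M. Elgindi, G.~Iyer, and I.-J. Jeong, \emph{Anomalous dissipation in passive scalar transport}, Arch. Ration. Mech. Anal. \textbf{243} (2022), 1151--1180.

\bibitem[EL24]{EL}
T.~M. Elgindi and K.~Liss, \emph{Norm growth, non-uniqueness, and anomalous dissipation in passive scalars}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

\bibitem[HCR25]{HCR}
E.~Hess-Childs and K.~Rowan, \emph{A universal total anomalous dissipator}, arXiv:2501.18526.

\bibitem[Huy26]{Huy}
L.~Huysmans, \emph{The sharp well-posedness threshold for transport and applications to fluid equations}, arXiv:2612.05928.

\bibitem[Ise13]{Is1}
P.~Isett, \emph{Regularity in time along the coarse scale flow for the incompressible Euler equations}, arXiv:1307.0565.

\bibitem[Ise17]{Is2}
P.~Isett, \emph{On the endpoint regularity in Onsager's conjecture}, arXiv:1706.01549.

\bibitem[IO14]{IO}
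P.~Isett and S.-J. Oh, \emph{On nonperiodic Euler flows with H\"older regularity}, arXiv:1402.2305.

\bibitem[LLT26]{LLT}
K.~L. Liss, K.~Luan, and C.~Tan, \emph{Sharpness of the Osgood threshold for anomalous dissipation and non-uniqueness in passive scalar transport}, arXiv:2611.24784.

\end{thebibliography}

\end{document}
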